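\documentclass[a4paper,10pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\cR}{\mathcal R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cI}{\mathcal I}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\one}{\mathbf 1}

\title{Large deviations for the extreme eigenvalues\\ of dense random regular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the adjacency matrix of a uniformly random $d$-regular graph on $n$ vertices when $d/n\to p\in(0,1)$. For every $p$, we prove that its second largest and its smallest eigenvalue, measured on the scale of the bulk, satisfy large deviation principles with speed $n$. The rate function agrees with that of the Gaussian Orthogonal Ensemble near the edge, and it agrees everywhere if and only if $p=1/2$. Otherwise two localized structures compete with the Gaussian mechanism: a block on about $\sqrt n$ vertices with atypical edge densities, and a bounded number of vertices with correlated neighborhoods. Each of them is needed for some values of the parameters.
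\end{abstract}

\section{Introduction}

The large deviations of the top eigenvalue of a random matrix were first understood for invariant ensembles. For the Gaussian Orthogonal Ensemble (GOE), the large deviation principle (LDP) is due to Ben Arous, Dembo and Guionnet \cite{BDG}. Ma\"ida \cite{Ma} allowed a rank-one perturbation, and Biroli and Guionnet \cite{BG} computed the joint rate of the eigenvalue and of the overlap of its eigenvector with the perturbation.

Matrices with independent entries came next. Guionnet and Husson \cite{GH} showed that random signs give the GOE rate. Augeri, Guionnet and Husson \cite{AGH} found that other bounded laws can give a smaller one, because the eigenvector localizes on about $\sqrt n$ sites. Cook, Ducatez and Guionnet \cite{CDG} then obtained full LDPs for a wide class of sub-Gaussian laws, with an application to centered adjacency matrices of dense Erd\H{o}s--R\'enyi graphs. For sparse Erd\H{o}s--R\'enyi graphs see \cite{AB,BhG}. All these works use the independence of the entries.

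For random regular graphs the relevant quantity is the second eigenvalue, which measures expansion. Its typical behavior is well understood. For fixed degree we refer to \cite{Fr,HMY}. In the dense regime, Tikhomirov and Youssef \cite{TY} proved that it is $O(\sqrt d)$, and He \cite{He} proved rigidity and Tracy--Widom fluctuations. The rigidity estimate shows that an outlier has probability smaller than any power of $n$. Large deviations under degree constraints are known for the limiting graphon, at speed $n^2$ \cite{DS}, and for subgraph counts in sparse graphs \cite{BD,BK}. These results do not see deviations of the eigenvalues on the scale $\sqrt n$ of the bulk. To our knowledge, the exponential rate of such deviations in a dense regular graph was not known for any density.

In this article we determine it for all densities. There are two difficulties. First, an Erd\H{o}s--R\'enyi graph is regular with probability $e^{-(1+o(1))(n\log n)/2}$. This is much smaller than the probabilities we want to compute, so estimates at speed $n$ do not survive the conditioning. Second, the conditioning changes the answer. At low density, a vertex of large degree is a cheap way to create an outlier, and regularity forbids it.

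We handle both difficulties by estimating together the equation for an eigenvector and the equations for the degrees. We count approximate eigenvectors, in the manner of the Kac--Rice formula. The same count gives the upper and the lower bound, and no convexity of the rate function is needed.

\section{Main results}

Let $d=d_n$ be such that $nd$ is even and $p_n=d/(n-1)\to p\in(0,1)$. Under $\Pp_d$, let $A$ be the adjacency matrix of a uniformly random simple $d$-regular graph on $\{1,\dots,n\}$, with eigenvalues $d=\lambda_1\ge\lambda_2\ge\dots\ge\lambda_n$. The rate function has three ingredients.

The first one is Gaussian. For $x\ge2$ and $s\ge0$, put
$$J(x,s)=\frac12\int_s^\infty\Big(x-y-\frac1y\Big)_+dy .$$
This is the cost of an eigenvalue above $x$ for a GOE matrix with a spike of strength $s$. In particular $J(x,0)=\frac12\int_2^x\sqrt{y^2-4}\,dy$ is the GOE rate.

The second one describes blocks on about $\sqrt n$ vertices. Let $\Lambda_p$ be the log-Laplace transform of a Bernoulli$(p)$ variable normalized to mean zero and variance one. Put
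$$K_p=\sup_{k\ge1}\ \sup_{\phi\in\R^k\setminus\{0\}}\ \frac{2}{|\phi|^4}\sum_{i,j=1}^k\Lambda_p(\phi_i\phi_j),\qquad \gamma_p=\frac1{4(K_p-1)}\in(0,\infty],$$
with the convention $\infty\cdot0=0$. The Kearns--Saul inequality \cite{KS} states that
\begin{equation}\label{ks}
\kappa_p:=\sup_{t\neq0}\frac{2\Lambda_p(t)}{t^2}=\frac{1-2p}{2p(1-p)\log\frac{1-p}{p}}\qquad(\kappa_{1/2}=1).
\end{equation}
For $p\ne1/2$ we have $\kappa_p>1$, and the supremum is attained at a point with the sign of $1-2p$. Hence $1\le K_p\le\kappa_p$, and $K_p=\kappa_p$ when $p\le1/2$.

The third one describes finitely many vertices with correlated neighborhoods. Put
$$\Psi_p(a)=\inf\ \mathrm{Ent}\big(\pi\,|\,\mathrm{Ber}(p)^{\otimes k}\big),$$
where $\mathrm{Ent}$ is the relative entropy. The infimum is over $k\ge1$ and over laws $\pi$ on $\{0,1\}^k$ whose one-dimensional marginals all equal $\mathrm{Ber}(p)$ and whose correlation matrix has largest eigenvalue at least $a$. Thus $\Psi_p$ is finite and non-decreasing, it vanishes for $a\le1$, and $\Psi_{1-p}=\Psi_p$.

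\begin{theo}\label{main}
For every $p\in(0,1)$, the law of $\lambda_2/\sqrt{np(1-p)}$ under $\Pp_d$ satisfies an LDP with speed $n$ and good rate function $I_p$. This function is infinite on $(-\infty,2)$. On $[2,\infty)$ it is strictly increasing and given by
\begin{equation}\label{rate}
I_p(x)=\inf_{s\ge0}\Big\{J(x,s)+\min\big(\gamma_ps^2,\ \Psi_p(sx)\big)\Big\}.
\end{equation}
\end{theo}

In words, the graph first builds a localized structure that acts on the other vertices as a spike of strength $s$. The rest of the deviation is Gaussian. The formula has the following consequences, proved in Section \ref{study}.
\begin{itemize}
\item {\it For every $p$, and $x$ close enough to $2$}: $I_p(x)=J(x,0)$.
\item {\it For $p=1/2$}: $I_p(x)=J(x,0)$ for all $x\ge2$.
\item {\it For $p\neq1/2$}: $I_p(x)<J(x,0)$ for all large $x$.
\item {\it For $p<1/2$ and $x\ge\sqrt{5/\varrho}$, where $\varrho=1-1/\kappa_p$}: the $\sqrt n$-block is optimal, and
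$$I_p(x)=J(x,s_+)+\frac{s_+^2}{4(\kappa_p-1)}<J(x,0),\qquad s_+=\frac{\varrho x+\sqrt{\varrho^2x^2-4\varrho}}2 .$$
\end{itemize}

At the other edge of the spectrum we have the following result.

\begin{theo}\label{least}
The law of $-\lambda_n/\sqrt{np(1-p)}$ under $\Pp_d$ satisfies an LDP with speed $n$ and good rate function $I_{1-p}$. For fixed $x>2$ and $p$ small enough, correlated neighborhoods are strictly cheaper than the other mechanisms:
$$I_{1-p}(x)<\inf_{s\ge0}\{J(x,s)+\gamma_{1-p}s^2\}.$$
\end{theo}

\section{Strategy of the proof}

Let $\Pp$ be the law of the Erd\H{o}s--R\'enyi graph with parameter $p_n$, and let $\cR$ be the event that it is $d$-regular. Then $\Pp_d=\Pp(\,\cdot\,|\cR)$. Put
$$\nu=\sqrt{np_n(1-p_n)},\qquad X_{ij}=\frac{A_{ij}-p_n}{\nu}\,1_{i\ne j},\qquad \xi_{ij}=\sqrt n\,X_{ij},$$
and let $\lambda$ be the largest eigenvalue of $X$. On $\cR$ we have $X\one=0$ and, since $\mathrm{Tr}X=0$, also $\lambda=(\lambda_2+p_n)/\nu$. It is therefore enough to prove the LDP for $\lambda$. We write $X_{B,S}$ for a submatrix and $X_B=X_{B,B}$. Vectors are extended by zero when needed.

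We use two known results. The enumeration formula of McKay and Wormald \cite{MW} gives $\Pp(\cR)\sim\sqrt2\,e^{1/4}\,\Pp(\mathrm{Bin}(n-1,p_n)=d)^n$, so that
\begin{equation}\label{mw}
\Pp(\cR)=(\sqrt{2\pi}\,\nu)^{-n}e^{o(n)}.
\end{equation}
By Wigner's theorem and \cite{GZ}, the spectral measure of $X$ leaves a fixed weak neighborhood of the semicircle law $\sigma$ with $\Pp$-probability at most $e^{-cn^2}$. Hence, for some $\delta_n\to0$, the event $\cG$ that their Kolmogorov distance is at most $\delta_n$ satisfies
\begin{equation}\label{conc}
\Pp(\cG^c)\le e^{-n^{3/2}} .
\end{equation}
This bound does survive the conditioning on $\cR$. By interlacing, on $\cG$ the spectral measure of any minor $X_B$ is within Kolmogorov distance $\delta_n+2(1-|B|/n)$ of $\sigma$.

Fix $x>2$ and put
$$G=\frac{x-\sqrt{x^2-4}}2,\qquad \ell=\int\log(x-y)\,d\sigma(y).$$
Then $x=G+1/G$, the function $x-y-1/y$ is positive exactly on $(G,1/G)$, and $J(x,0)=x^2/4-1/2-\ell$. The last identity holds at $x=2$, where $\ell=1/2$, and both sides have derivative $x/2-G$.

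If $X$ has an eigenvalue near $x$, its $\eps$-approximate eigenvectors fill a volume of about $e^{-n\ell}$ times that of a ball of radius $\eps$. We estimate the expectation of this volume on $\cR$. The result is expressed through
$$\cQ(\mu_1,\mu_2)=\frac{x^2}4-\frac{x\mu_1}2+\frac{\mu_2}2-\frac{\mu_1^2}4,\qquad \cI(s,t)=\cQ(st,s^2t)-\frac12-\ell-\frac12\log(1-t).$$
For $s(1-t)\le1$, $\cI(s,t)$ is, up to a constant depending on $s$, the joint rate found in \cite{BG} for the eigenvalue $x$ and the squared overlap $t$ of a GOE matrix with spike $s$. For $s>0$, a direct computation gives
$$\cI(s,t)=J(x,0)-\frac12\int_{s(1-t)}^s\Big(x-y-\frac1y\Big)dy .$$
Consequently, for all $s\ge0$ and $t\in[0,1)$,
\begin{equation}\label{IJ}
\cI(s,t)\ge J(x,s),\quad\text{with equality if } 0<s\le 1/G\text{ and }t=(1-G/s)_+ .
\end{equation}

To deal with the degrees, we set aside a small set $R$ of vertices. Summing over the edges that meet $R$ replaces the indicator of $\cR$ by a smooth function of the remaining edges. Most of these edges can then be replaced by Gaussian variables.

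\section{Preliminary estimates}

\subsection*{Comparison with Gaussian entries}

The next lemma is a multiplicative form of Lindeberg's replacement argument (see e.g.\ \cite{Ch}).

\begin{lemma}\label{lind}
Let $(\xi_e)$ be independent normalized Bernoulli$(p_n)$ variables and $(\xi'_e)$ independent standard Gaussian variables. If $|\partial_e^k\Phi|\le m_e^k$ for $k=1,2,3$ and all $e$, then
$$\big|\log\E e^{\Phi(\xi)}-\log\E e^{\Phi(\xi')}\big|\le C\sum_em_e^3 .$$
Replacing a variable equal to $0$ by a standard Gaussian changes $\log\E e^\Phi$ by at most $C(m_e+m_e^2)$.
\end{lemma}

\begin{proof}
Replace one variable at a time, the others being frozen. Let $F(y)=e^{\Phi(y)-\Phi(0)}$ be the resulting function of one variable, and $m=m_e$. Then $e^{-m|y|}\le F(y)\le e^{m|y|}$. This proves the last claim. It also bounds $|\log\E F(\xi_e)-\log\E F(\xi_e')|$ by $Cm^2\le Cm^3$ when $m\ge1$. When $m\le1$, we have $|F'''(y)|\le5m^3e^{|y|}$. Since the first two moments agree, the two expectations differ by at most $Cm^3$, and both are at least $e^{-1}$.
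\end{proof}

Let $H$ be a GOE matrix on a subset of $\{1,\dots,n\}$, with density proportional to $e^{-n\mathrm{Tr}H^2/4}$. For vectors $U\ne0$ and $\zeta$, put
\begin{equation}\label{eta}
\eta=\frac{\zeta}{|U|^2}-\frac{\ip\zeta U}{2|U|^4}\,U,\qquad \Delta=\eta U^T+U\eta^T .
\end{equation}
Then $\Delta U=\zeta$. If $\ip\zeta U=(x-\mu_1)|U|^2$ and $|\zeta|^2=(x^2-2x\mu_1+\mu_2)|U|^2$, then
\begin{equation}\label{cost}
\frac1n\log\E e^{n\ip\eta{HU}}=\frac14\mathrm{Tr}\Delta^2=\frac12\ip\eta\zeta=\cQ(\mu_1,\mu_2).
\end{equation}
Tilting the law of $H$ by $e^{n\ip\eta{HU}}$ translates it by $\Delta$.

Let now $U,e$ be vectors of bounded norm with Gram matrix $\Gamma$, and let $B$ be a set of $N$ indices. Consider $\Xi=\big(\sqrt n(HU)_i,\sqrt n(He)_i\big)_{i\in B}$. The identity
$$n\,\mathrm{Cov}\big(\ip{a}{Hb},\ip{a'}{Hb'}\big)=\ip a{a'}\ip b{b'}+\ip a{b'}\ip{a'}b$$
shows that
\begin{equation}\label{cov}
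\mathrm{Cov}(\Xi)=\Gamma\otimes I_N+\big(\text{a bounded matrix supported on }\R^2\otimes\mathrm{span}(U_B,e_B)\big).
\end{equation}

\begin{lemma}\label{gauss}
Assume $\det\Gamma>0$. Let $F>0$ be an integrable function on $\R^2$ such that $\log F$ is Lipschitz. Uniformly in $c_i\in\R^2$,
$$\E\prod_{i\in B}F(\Xi_i+c_i)\le e^{O(\sqrt n)}\Big(\frac{\int F}{2\pi\sqrt{\det\Gamma}}\Big)^N .$$
\end{lemma}

\begin{proof}
By \eqref{cov}, the component of $\Xi$ in the exceptional subspace, which has dimension at most four, is independent of the orthogonal component. Condition on it and absorb it in the $c_i$. Then add an independent Gaussian vector in this subspace, so that the total covariance becomes $\Gamma\otimes I_N$. The logarithm of the product is $O(\sqrt n)$-Lipschitz, so by Jensen's inequality this lowers the expectation by a factor at most $e^{O(\sqrt n)}$. The $N$ pairs are now independent, with densities at most $(2\pi\sqrt{\det\Gamma})^{-1}$.
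\end{proof}

\subsection*{Completing the degrees}

Let $\varphi$ be the standard Gaussian density. Given $\eps>0$, let $g=\varphi+\eps\hat g$, where $\hat g$ is the probability density proportional to $\exp(-\frac12\sqrt{1+y^2})$. The first three derivatives of $\log g$ are bounded. We write $g_\rho(y)=\rho^{-1}g(y/\rho)$, and similarly $\varphi_\rho$.

\begin{lemma}\label{deg}
Let $R$ be a set of $r=\rho^2n$ vertices, where $\rho$ converges to a number in $(0,1)$. For $i\notin R$ put $D_i=\sum_{j\notin R}X_{ij}$, and let $\bar D=n^{-1}\sum_{i\notin R}D_i$. The following holds for $n$ large, with $C$ depending only on $p$.

(a) Let $Z,W,B$ be a partition of $R^c$. Given all the edges that meet $Z$ or avoid $R$, the probability of $\cR$ is at most
$$(C/\sqrt r)^{r+|W|}\prod_{i\in B}\nu^{-1}g_\rho(D_i).$$

(b) Given the edges that avoid $R$, if $\max_i|D_i|\le2\log^2n$, the probability of $\cR$ is at least
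$$C^{-r}\nu^{-n}e^{o(n)}\,e^{-n\bar D^2/(2\rho^4)}\prod_{i\notin R}\varphi_\rho(D_i).$$
\end{lemma}

\begin{proof}
A vertex $i\notin R$ has degree $d$ if and only if $\sum_{j\in R}X_{ij}=-D_i$. These events are conditionally independent. By Stirling's formula, each has probability $(1+o(1))\nu^{-1}\varphi_\rho(D_i)$ uniformly for $|D_i|\le2\log^2n$, and at most $C(\rho\nu)^{-1}e^{-|D_i|/\rho}$ in all cases. For $n$ large it is therefore at most $\nu^{-1}g_\rho(D_i)$, and at most $C/\sqrt r$.

For (a), we then reveal the edges inside $R$ vertex by vertex. A vertex with $j\ge1$ unrevealed edges gets degree $d$ with probability at most $C/\sqrt j$. The product of these bounds is at most $(C/\sqrt r)^r$.

For (b), suppose that all degrees outside $R$ equal $d$. The degrees in $R$ sum to $rd$ if and only if $\sum_{j,j'\in R}X_{jj'}=n\bar D$. This prescribes the number of edges inside $R$, and the prescribed value is an integer because $nd$ is even. It lies $o(r^2)$ away from the mean, so by Stirling's formula its probability is at least $cn^{-1}\exp(-(1+o(1))n\bar D^2/(4\rho^4))$.

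Condition on this event too. The degrees in $R$ are now exchangeable, with mean $d$. Each is a sum of independent Bernoulli variables and of an independent hypergeometric variable, so its variance is at most $n$. With probability at least $1/2$ we thus have $\sum_{j\in R}|\deg j-d|\le2r\sqrt n$. At most $(C\sqrt n)^r$ integer vectors satisfy this inequality, so some degree vector has probability at least $(C\sqrt n)^{-r}$.

It remains to see that the constant vector is a most likely one. This is a classical switching argument. For $j,j'\in R$ and any third vertex $i$, the conditional law is invariant under exchanging $A_{ij}$ and $A_{ij'}$. Given all the sums $A_{ij}+A_{ij'}$ and all the other edges, $\deg j-\deg j'$ is therefore a sum of independent uniform signs, while $\deg j+\deg j'$ and the other degrees are fixed. So if $\deg j\ge\deg j'+2$, moving one unit from $j$ to $j'$ does not decrease the probability of the degree vector. Such moves lead to the constant vector.
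\end{proof}

As a first consequence we get exponential tightness. Split the vertices into three nearly equal parts. Then $\|X\|\le9\max_R\|X_{R^c}\|$, where $R$ ranges over the parts. A net argument and Hoeffding's inequality give $\Pp(\|X_{R^c}\|>M/9)\le e^{(C-cM^2)n}$. Lemma \ref{deg}(a) with $W=R^c$, together with \eqref{mw}, yields
\begin{equation}\label{tight}
\Pp_d(\|X\|>M)\le e^{(C-cM^2)n}.
\end{equation}

\subsection*{The function $\Psi_p$}

Put $\chi(a)=\frac12(a-1-\log a)$.

\begin{lemma}\label{psi}
For $a\ge1$ we have $\Psi_p(a)\ge\chi(a)/\kappa_p$. The function $\Psi_p$ is strictly increasing on $[1,\infty)$, and in its definition the largest eigenvalue may be required to equal $a$.
\end{lemma}

\begin{proof}
Let $\pi$ be admissible, with normalized coordinates $\xi_1,\dots,\xi_k$, and let $m_j=\E_\pi[\xi_j|\xi_1,\dots,\xi_{j-1}]$. The chain rule and \eqref{ks} give
$$\mathrm{Ent}(\pi|\mathrm{Ber}(p)^{\otimes k})=\sum_j\E_\pi\sup_t\{tm_j-\Lambda_p(t)\}\ge\frac1{2\kappa_p}\sum_j\E_\pi m_j^2 .$$
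Let $a_j$ be the largest eigenvalue of the correlation matrix of $\xi_1,\dots,\xi_j$, so that $a_1=1$. Suppose $a_j>a_{j-1}$. Then $a_j$ is an eigenvalue of the covariance matrix of $(Y,\xi_j)$, for some $Y=\sum_{i<j}z_i\xi_i$ with $|z|=1$. With $v=\E_\pi Y^2\le a_{j-1}$, this means that $(a_j-1)(a_j-v)=(\E_\pi Ym_j)^2\le v\,\E_\pi m_j^2$. Hence
$$\E_\pi m_j^2\ge\frac{(a_j-1)(a_j-a_{j-1})}{a_{j-1}}\ge\int_{a_{j-1}}^{a_j}\Big(1-\frac1y\Big)dy .$$
Summing over $j$ proves the first claim.

For $t\in[0,1]$, the mixture $t\pi+(1-t)\mathrm{Ber}(p)^{\otimes k}$ has largest eigenvalue $1+t(a_k-1)$, and at most $t$ times the entropy of $\pi$. Since $\Psi_p>0$ on $(1,\infty)$, this gives the other two claims.
\end{proof}

\section{Proof of Theorem \ref{main}: the upper bound}

We show that for $x>2$,
\begin{equation}\label{ub}
\lim_{\delta\to0}\limsup_{n\to\infty}\frac1n\log\Pp_d(|\lambda-x|\le\delta)\le-I_p(x).
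\end{equation}
Fix $M$ large, $\eps>0$ small and a large integer $T$. By \eqref{mw}, \eqref{conc} and \eqref{tight}, it suffices to bound the probability of
$$\mathcal E=\cR\cap\cG\cap\{\|X\|\le M,\ |\lambda-x|\le1/T\}.$$
In this section $o(1)$ denotes a quantity that vanishes when $n\to\infty$ and then $T\to\infty$, with $\eps$ fixed, and $o(n)=n\,o(1)$. Constants $C,c$ depend only on $p,x,M$. We write $K=K_p$.

\medskip\noindent{\bf Step 1: splitting the eigenvector.}
On $\mathcal E$, let $u\perp\one$ be a unit eigenvector for $\lambda$. As in \cite{CDG}, we separate the scales of its coordinates by pigeonholing. The intervals $(1/(TL),T/L]$ with $L\in\{T^2,T^4,\dots,T^{2T}\}$ are disjoint. So for one such $L$, the coordinates with modulus in this interval have total squared mass at most $1/T$. Put
$$Z=\{i:|u_i|>T/L\},\qquad W=\{i:L/\sqrt n<|u_i|\le T/L\}.$$
Let $R$ index the $r=\lceil n/T^2\rceil$ smallest coordinates in modulus, and let $\rho=\sqrt{r/n}$. Let $B$ be the set of the remaining indices and $N=|B|$. Then $|Z|\le L^2/T^2$ and $|Z\cup W|\le n/L^2$. It follows that $N=n-o(n)$ and that $\|X_{Z,Z\cup W}\|\le C/T$. Also $|u_R|=o(1)$.

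We approximate $(u_Z,u_W)$ within $o(1)$ by a point $(z,w)$ of a fixed $1/T$-net of
$$\{(z,w)\in\R^Z\times\R^W:\ |z|^2+|w|^2\le1,\ \|w\|_\infty\le1/(TL)\}.$$
There are $e^{o(n)}$ possible choices of $(L,Z,W,R,z,w)$. Put
$$f=X_{B,Z}\,z,\qquad a=|f|^2/|z|^2\le M^2,\qquad e=\one_{W\cup B}/\sqrt n,$$
with $a=0$ if $z=0$. Note that $\sqrt n\|f\|_\infty\le CL$.

\medskip\noindent{\bf Step 2: many approximate eigenvectors.}
Let $\Theta=\max(|X_B-x|,x-2)$, in the sense of functional calculus. On $\mathcal E$ we have $\|\Theta^{-1}\|\le C$, $\|(X_B-x)\Theta^{-1}\|\le1$ and $\det\Theta=e^{n\ell+o(n)}$. For $h\in\R^B$ with $|h|\le\eps$, put
$$v=u_B+\Theta^{-1}h,\qquad U=(w,v)\in\R^{W\cup B},\qquad V=\sqrt n\,v.$$
Restrict the equation $Xu=\lambda u$ to $B$, $W$ and $Z$, and use $|u|=1$ and $u\perp\one$. For $T$ large, we get
\begin{gather}
|(XU)_B+f-xv|\le\eps',\qquad \big|\ip w{XU}-x|w|^2\big|\le C\eps,\label{c1}\\
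\big|\ip fv-x|z|^2\big|+\big||z|^2+|U|^2-1\big|+|\ip Ue|\le C\eps,\label{c2}
\end{gather}
with a deterministic $\eps'=\eps+o(1)$. If $h$ is uniform in the ball, each $\sqrt n(\Theta^{-1}h)_i$ has a bounded third absolute moment. So for at least half of the ball we also have
\begin{equation}\label{c3}
\sum_{i\in B}|V_i|^3\le CLn .
\end{equation}
The vectors $V$ satisfying \eqref{c1}--\eqref{c3} therefore fill a volume at least $(2\pi e)^{n/2}\eps^Ne^{-n\ell+o(n)}$. Let $\mathcal F$ be the $\sigma$-field generated by the edges that meet $Z$. By Fubini's theorem,
\begin{equation}\label{first}
\Pp(\mathcal E)\le e^{n\ell+o(n)}\max_{L,Z,W,R,z,w}\ \E\Big[1_{a\le M^2}\int_{\eqref{c2},\eqref{c3}}\frac{\Pp(\cR\text{ and }\eqref{c1}\,|\,\mathcal F)}{(2\pi e)^{n/2}\eps^N}\,dV\Big].
\end{equation}

\medskip\noindent{\bf Step 3: the probability for a fixed vector.}
Fix the edges that meet $Z$, with $a\le M^2$, and fix $V$ satisfying \eqref{c2} and \eqref{c3}. Since $x|z|^2\le M|v|+C\eps$, we have $|U|\ge c$. Define
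$$\beta=\frac{|w|^2}{|U|^2},\qquad \tau=\frac{x+\ip fv/|U|^2}{2+2(K-1)\beta(2-\beta)}>0,\qquad \theta=2(K-1)\tau\beta,$$
$$\mu_1=\frac{\ip fv}{|U|^2}+\theta\beta,\qquad \mu_2=\frac{|f|^2}{|U|^2}+\theta^2\beta,\qquad \zeta=xU-f-\theta w .$$
Let $\eta$ be given by \eqref{eta}. Then \eqref{cost} applies and $|\eta|\le C$. The choice of $\tau$ ensures that $\tau=(x+\mu_1)/2-\theta$, that is, $\eta_W=\tau w/|U|^2$. Hence \eqref{c1} implies
$$\ip\eta{XU}\ge\ip\eta{xU-f}-C\eps=2\cQ(\mu_1,\mu_2)+\theta\tau\beta-C\eps .$$
Put $Y=\sqrt n\,((XU)_B+f-xv)$. Then \eqref{c1} also implies $|Y|^2\le n\eps'^2$, and therefore $1\le(2\pi e)^{n/2}\eps'^N\prod_{i\in B}g_{\eps'}(Y_i)$. With Lemma \ref{deg}(a), the integrand in \eqref{first} is thus at most
\begin{equation}\label{tilt}
\nu^{-n}e^{-2n\cQ(\mu_1,\mu_2)-n\theta\tau\beta+C\eps n+o(n)}\ \E\Big[e^{n\ip\eta{XU}}\prod_{i\in B}g_{\eps'}(Y_i)\,g_\rho(D_i)\,\Big|\,\mathcal F\Big].
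\end{equation}

We now replace $X_{W\cup B}$ by $H$. The entries inside $W$ only appear in the factor $\exp(n\tau\ip w{Xw}/|U|^2)$. By the definition of $K_{p_n}$, its expectation is
$$\exp\sum_{i<j}\Lambda_{p_n}\big(2\tau\sqrt n\,w_iw_j/|U|^2\big)\le\exp(nK_{p_n}\tau^2\beta^2),$$
whereas for $H$ it is $\exp(n\tau^2\beta^2)$. Moreover $K_{p_n}\to K$, because $\Lambda_{p_n}(t)/t^2\to\Lambda_p(t)/t^2$ uniformly in $t\neq0$.

For the other entries we use Lemma \ref{lind}. Put $b_i=1+|V_i|+\sqrt n|f_i|$, so that $\sum b_i^2\le Cn$ and $\sum b_i^3\le CLn$. We can take
$$m_{ij}=C_\eps\big(b_i|w_j|+T/\sqrt n\big)\quad(i\in B,\ j\in W),\qquad m_{ij}=C_\eps Tb_ib_j/\sqrt n\quad(i,j\in B).$$
Since $\sum|w_j|^3\le1/(TL)$, the total error, including the Gaussian diagonal, is at most $C_\eps n/T+C_{\eps,T}\sqrt n=o(n)$.

For $H$, the exponential factor contributes $e^{n\cQ(\mu_1,\mu_2)}$ and translates the matrix. The pairs $(Y_i,D_i)$ are deterministic translates of the $\Xi_i$. By \eqref{c2}, $\det\Gamma\ge|U|^2-C\eps$. So Lemma \ref{gauss} bounds the remaining expectation by $(2\pi|U|)^{-n}e^{C\eps n+o(n)}$. Finally, $\theta\tau\beta-(K-1)\tau^2\beta^2=\gamma_p\theta^2$. Using \eqref{mw}, we conclude that \eqref{tilt} is at most
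\begin{equation}\label{fixed}
\Pp(\cR)\,(2\pi|U|^2)^{-n/2}\exp\big(-n\cQ(\mu_1,\mu_2)-n\gamma_p\theta^2+C\eps n+o(n)\big).
\end{equation}

\medskip\noindent{\bf Step 4: integration.}
The integrand in \eqref{first} vanishes unless the vertices of $Z$ have degree $d$. In that case the empirical law of the independent columns $(A_{ij})_{j\in Z}$, $i\notin Z$, has marginals $p_n+O(|Z|/n)$. If moreover $a\ge a_0$, the matrix of second moments of its normalized coordinates has an eigenvalue at least $a_0$. Since $|Z|$ is bounded for fixed $T$, the method of types shows that these two conditions hold together with probability at most $e^{-n\Psi_p(a_0)+o(n)}$.

Put $q=\ip vf/|f|$, or $q=0$ if $f=0$. We cut the ranges of $a$, $q$ and $|v|^2-q^2$ into intervals of length $\eps$. The set of $V$ corresponding to one cell has volume at most $(2\pi e(|v|^2-q^2+\eps))^{n/2}e^{o(n)}$, evaluated at any point of the cell. By \eqref{first} and \eqref{fixed}, $\frac1n\log\Pp_d(\mathcal E)$ is at most
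$$\sup\Big\{\ell+\frac12+\frac12\log\frac{|v|^2-q^2+\eps}{|U|^2}-\cQ(\mu_1,\mu_2)-\gamma_p\theta^2-\Psi_p(a-\eps)\Big\}+C\eps+o(1).$$
The expression in braces depends only on the five bounded numbers $|z|,|w|,|v|,q,a$. They are constrained by the first two terms of \eqref{c2}, where $\ip fv=q|z|\sqrt a$.

Let $n\to\infty$, then $T\to\infty$, then $\eps\to0$, and take a limit point of near-maximizers. It satisfies $q|z|\sqrt a=x|z|^2$. Put $s=a/x$ if $z\ne0$ and $s=0$ otherwise. In both cases $\ip fv=sq^2$ and $|f|^2=s^2q^2$. With $\alpha=q^2/|U|^2$ and $t=\alpha+\beta$, we get
$$\mu_1=s\alpha+\theta\beta,\qquad\mu_2=s^2\alpha+\theta^2\beta,\qquad\frac{|v|^2-q^2}{|U|^2}=1-t.$$
If $t=1$ the limit is $-\infty$. Otherwise put $\bar s=\mu_1/t$, or $\bar s=0$ if $t=0$. Then $\bar s\le\max(s,\theta)$, and $\mu_2\ge\bar s^2t$ by the Cauchy--Schwarz inequality. Write $\Psi_p^-$ for the left limit of $\Psi_p$. By \eqref{IJ}, the limit is at most
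$$-\cI(\bar s,t)-\gamma_p\theta^2-\Psi_p^-(sx)\ \le\ -J(x,\bar s)-\min\big(\gamma_p\bar s^2,\Psi_p^-(\bar sx)\big).$$
Since $J(x,\cdot)$ is continuous, this is at most $-I_p(x)$. This proves \eqref{ub}.

\section{Proof of Theorem \ref{main}: the lower bound}

We show that for $x>2$ and $\delta>0$,
\begin{equation}\label{lb}
\liminf_{n\to\infty}\frac1n\log\Pp_d(\lambda>x-\delta)\ge-I_p(x).
\end{equation}
In this section $o(1)$ vanishes when $n\to\infty$ and then $\eps\to0$, and $o(n)=n\,o(1)$. We split the vertices into a set $R$ of size $\eps^2n$ (changing $\eps$ by $O(1/n)$ to make this an integer), a set $S$ of size $O(\sqrt n)$, and the rest $B$, of size $N$. We first show how a structure planted on $S$ produces an outlier, and then we construct such structures.

\subsection*{From a planted structure to an outlier}

Let $a\ge1$ and $0\le b<x$. We say that $(a,b)$ {\it can be planted at cost $c_*$} if, for every small $\eps$, there are a set $S$, a unit vector $y\in\R^S$ and an event with the following properties. The event depends only on the edges inside $S$ and between $S$ and $B$. It has $\Pp$-probability at least $e^{-nc_*+o(n)}$. On it, with $f=X_{B,S}\,y$,
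\begin{equation}\label{seed}
\begin{gathered}
\ip y{Xy}\ge b-o(1),\qquad |f|^2=a+o(1),\qquad \sqrt n\|f\|_\infty\le\log n,\\
\max_{j\in S}\Big|\sum_{i\in B}X_{ij}\Big|\le\log n,\qquad\max_{i\in B}\Big|\sum_{j\in S}X_{ij}\Big|\le n^{-1/5}.
\end{gathered}
\end{equation}

\begin{prop}\label{plant}
If $(a,b)$ can be planted at cost $c_*$ and $s=a/(x-b)\le1/G$, then the left-hand side of \eqref{lb} is at least $-c_*-J(x,s)$.
\end{prop}

\begin{proof}
We condition on a configuration satisfying \eqref{seed}. All estimates below are uniform in this configuration.

\medskip\noindent{\bf Step 1: test vectors.}
Put $t=(1-G/s)_+$, $\hat f=f/|f|$ and $e=\one_B/\sqrt n$. By \eqref{seed}, $|\ip fe|\le\|y\|_1n^{-1/2}\log n=O(n^{-1/5})$. Let $\mathcal V$ be the set of vectors
$$V=\sqrt n\,v=\sqrt{nt}\,\hat f+\sqrt{1-t}\,h,$$
where $h\in\R^B$ satisfies $\big||h|^2-N\big|\le n^{2/3}$ and $\|h\|_\infty+|\ip h{\hat f}|+|\ip he|\le\log n$. A standard Gaussian vector satisfies these conditions with probability tending to one. Hence
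\begin{equation}\label{vol}
\mathrm{vol}(\mathcal V)\ge(2\pi e(1-t))^{n/2}e^{o(n)}.
\end{equation}
For $V\in\mathcal V$ we have $|v|=1+o(1)$, $\ip v{\hat f}=\sqrt t+o(1)$, $\ip ve=O(n^{-1/5})$ and $\|V\|_\infty\le3\log n$. Fix such a $V$ and put
$$\zeta=xv-s\sqrt t\,\hat f,\qquad Y=\sqrt n\,(X_Bv-\zeta),\qquad D'=\sqrt n\,X_Be,\qquad\bar D'=\ip e{X_Be}.$$
The vector $U=(s\sqrt t\,y/|f|,\ v)\in\R^{S\cup B}$ satisfies
\begin{equation}\label{ray}
\ip U{(X-x)U}\ge\frac{\ip vY}{\sqrt n}+st-\frac{s^2t(x-b)}a-o(1)\ge-\frac{2|Y|}{\sqrt n}-o(1).
\end{equation}

\medskip\noindent{\bf Step 2: a smoothed constraint.}
Let $\psi$ be even and $C^3$, with $\psi(0)=0$, $0\le\psi''\le1$ and $|\psi'''|\le2$, such that $\psi''=1$ on $[0,\log^2n]$ and $\psi''=0$ on $[\log^2n+1,\infty)$. Then $\psi(u)\le u^2/2$, $\psi'^2\le2\psi$ and $|\psi'|\le2\log^2n$. Define
$$\Phi=-\sum_{i\in B}\big(\psi(Y_i/\eps)+\psi(D_i'/\eps)\big)-n\,\psi(\bar D'/\eps^2).$$
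We claim that
\begin{equation}\label{part}
\E e^\Phi\ge\eps^{2N}\exp\big(-n\cQ(st,s^2t)+o(n)\big).
\end{equation}
Lemma \ref{lind}, with $m_{ij}=C_\eps n^{-1/2}\log^3n$, allows us to replace $X_B$ by $H$. We then bound $\psi(u)$ by $u^2/2$, and translate $H$ by the matrix $\Delta$ of \eqref{eta} built from $v$ and $\zeta$. We have $\Delta v=\zeta$, $|\Delta e|=O(n^{-1/5})$ and $\frac14\mathrm{Tr}\Delta^2=\cQ(st,s^2t)+o(1)$. By the symmetry $H\to-H$, dropping the terms that are linear in $H$ can only decrease the integral. What remains is $e^{-n\cQ(st,s^2t)+o(n)}$ times a centered Gaussian integral. By \eqref{cov}, and since the term in $\bar D'$ has rank one, this integral is at least
$$c_\eps\det(I_2+\eps^{-2}\Gamma)^{-N/2}=\eps^{2N}e^{o(n)},$$
where $\Gamma=I_2+o(1)$ is the Gram matrix of $v$ and $e$. This proves \eqref{part}.

\medskip\noindent{\bf Step 3: removing the truncation.}
Let $\mu$ be the probability measure proportional to $e^\Phi d\Pp$. By \eqref{part}, for $\eps$ small, the event $\mathcal A=\{-\Phi\le3n\log(1/\eps)\}$ has $\mu$-probability tending to one. Let $\mathcal B_i=\{\max(|Y_i|,|D'_i|)>\eps\log^2n\}$. We claim that $\mu(\mathcal A\cap\mathcal B_i)\le e^{-c_\eps\log^4n}$.

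Fix the entries outside row $i$, in such a way that $\mathcal A$ can still occur, and let $\xi=(\xi_{ij})_{j\in B\setminus\{i\}}$. Expand at $\xi=0$ all the terms of $\Phi$ except the two with index $i$. Since $|\psi''|\le1$,
$$\Phi=\mathrm{const}-\psi(Y_i/\eps)-\psi(D_i'/\eps)+\ip\omega\xi+O_\eps(\log^2n).$$
Here
$$|\omega_j|\le C_\eps\frac{\log n}{\sqrt n}\Big(|\psi'(Y_j/\eps)|+|\psi'(D_j'/\eps)|+|\psi'(\bar D'/\eps^2)|\Big),$$
the right-hand side being evaluated at $\xi=0$. As $\psi'$ is Lipschitz, $\psi'^2\le2\psi$, and $\mathcal A$ holds for some value of $\xi$, we get $|\omega|\le C_\eps\log n$.

Under $\Pp$, the variables $Y_i$ and $D_i'$ are sub-Gaussian with bounded constants and means $O(\log n)$. So $\Pp(\mathcal B_i)\le e^{-c_\eps\log^4n}$. Also $\E e^{2\ip\omega\xi}\le e^{C_\eps\log^2n}$ by Hoeffding's lemma, and $\E e^{\Phi-\mathrm{const}}\ge e^{-C_\eps\log^2n}$ by Jensen's inequality. The claim follows from the Cauchy--Schwarz inequality.

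Thus $\mathcal A'=\mathcal A\setminus\bigcup_i\mathcal B_i$ satisfies $\mu(\mathcal A')\ge1/2$. On $\mathcal A'$, every argument of $\psi$ lies in the range where $\psi(u)=u^2/2$. In particular $|Y|^2/n\le6\eps^2\log(1/\eps)$. By \eqref{ray}, we get $\lambda>x-\delta$ on $\mathcal A'$ for $\eps$ small and $n$ large.

\medskip\noindent{\bf Step 4: regularity and integration.}
With the notation of Lemma \ref{deg}, \eqref{seed} gives $D_i=D_i'+O(n^{-1/5})$ for $i\in B$ and $|D_j|\le2\log n$ for $j\in S$. It also gives $\bar D=\bar D'+O(n^{-1/5})$. Apply Lemma \ref{deg}(b) with $\rho=\eps$ on the event $\mathcal A'$, and then \eqref{part} and \eqref{mw}:
$$\E\Big[1_{\cR\cap\{\lambda>x-\delta\}}\prod_{i\in B}\varphi_\eps(Y_i)\Big]\ge\frac{\nu^{-n}e^{o(n)}}{(2\pi\eps^2)^N}\,\E[e^\Phi1_{\mathcal A'}]\ge\frac{\Pp(\cR)}{(2\pi)^{n/2}}\,e^{-n\cQ(st,s^2t)+o(n)}.$$
Integrate over $V\in\mathcal V$. By \eqref{vol} and the equality case of \eqref{IJ},
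\begin{equation}\label{count}
\E\Big[1_{\cR\cap\{\lambda>x-\delta\}}\int_{\mathcal V}\prod_{i\in B}\varphi_\eps(Y_i)\,dV\Big]\ge\Pp(\cR)\,e^{-nJ(x,s)-n\ell+o(n)}.
\end{equation}
On the other hand, $Y$ is $(X_B-x)V$ plus a vector that does not depend on $V$, and $|V|^2\le4n$ on $\mathcal V$. Hence
$$\int_{\mathcal V}\prod_i\varphi_\eps(Y_i)\,dV\le e^{2\eps n}\int_{\R^B}e^{-\eps|V|^2/2}\prod_i\varphi_\eps(Y_i)\,dV\le e^{2\eps n}\det\big((X_B-x)^2+\eps^3\big)^{-1/2}.$$
This is always at most $C_\eps^n$. On $\cG$ it is at most $e^{-n\ell+o(n)}$, since the error due to interlacing is $O(n\eps^2\log(1/\eps))$. We now average \eqref{count} over the planted event. The contribution of $\cG^c$ is negligible by \eqref{conc}. We obtain $\Pp(\cR,\lambda>x-\delta)\ge\Pp(\cR)e^{-nc_*-nJ(x,s)+o(n)}$.
\end{proof}

In \eqref{rate} we may restrict to $s\le1/G$, because $J(x,\cdot)$ vanishes from this point on. Also $J(x,\cdot)$ is constant on $[0,G]$, and $1/x<G$. To prove \eqref{lb}, it therefore suffices to achieve the rate $J(x,s)+\Psi_p(sx)$ for $s\in[1/x,1/G]$ and, when $K_p>1$, the rate $J(x,s)+\gamma_ps^2$ for $s\in(G,1/G)$.

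\subsection*{Correlated neighborhoods}

Let $a=sx\ge1$. Let $\pi$ be a law on $\{0,1\}^k$ with marginals $\mathrm{Ber}(p)$, whose correlation matrix has largest eigenvalue $a$, with unit eigenvector $y$. Changing each bit with a vanishing probability, we get laws $\pi_n\to\pi$ with marginals $\mathrm{Ber}(p_n)$. Take $|S|=k$. Ask that the empirical law of the columns $(A_{ij})_{j\in S}$, $i\in B$, be a given type at distance $O(1/n)$ from $\pi_n$. Then \eqref{seed} holds with $b=0$, and the cost is $\mathrm{Ent}(\pi|\mathrm{Ber}(p)^{\otimes k})$. Proposition \ref{plant} and Lemma \ref{psi} give the rate $J(x,s)+\Psi_p(sx)$.

\subsection*{A block on about $\sqrt n$ vertices}

Let $s\in(G,1/G)$, and put $b=x-1/s\in(s,1/G)$ and $a=b/s>1$. Then $a/(x-b)=b$. A direct computation and the Cauchy--Schwarz inequality give
$$J(x,s)-J(x,b)=\frac{(b-s)^2}4+\chi(a),\qquad\frac{b^2}{4K_p}\le\gamma_ps^2+\frac{(b-s)^2}4 .$$
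By Proposition \ref{plant}, it is enough to plant $(a,b)$ at a cost arbitrarily close to $b^2/(4K_p)+\chi(a)$.

Choose $\phi\in\R^k$ such that $K'=2|\phi|^{-4}\sum_{l,l'}\Lambda_p(\phi_l\phi_{l'})$ is close to $K_p$. Put $m=\sum_{l,l'}\phi_l\phi_{l'}\Lambda_p'(\phi_l\phi_{l'})>0$. Let $S$ consist of $k$ classes of $\lfloor b|\phi|^2\sqrt n/m\rfloor$ vertices each. Let $y$ be the unit vector that is proportional to $\phi_l$ on class $l$, so that $\|y\|_\infty=O(n^{-1/4})$. We change the law of the edges as follows.

Inside $S$, we tilt each $\xi_{jj'}$ by $\exp(\phi_l\phi_{l'}\xi_{jj'})$, where $l,l'$ are the classes of $j,j'$. Under the new law, $\ip y{Xy}\to b$ in probability. The log-likelihood ratio divided by $n$ converges in probability to
$$\frac{b^2|\phi|^4}{2m^2}\Big(m-\frac{K'|\phi|^4}2\Big)=\frac{b^2}2\Big(u-\frac{K'u^2}2\Big)\le\frac{b^2}{4K'},\qquad u=\frac{|\phi|^4}m .$$

Between $S$ and $B$, we tilt each column independently by $F(\sqrt nf_i)$, where $\sqrt nf_i=\sum_jy_j\xi_{ij}$. Here $F$ is a smooth, even and positive truncation of $u\mapsto e^{(1-1/a)u^2/2}$, constant outside a compact set that grows as $\eps\to0$. By the central limit theorem and the law of large numbers, with probability tending to one, $|f|^2=a+o(1)$ and the log-likelihood ratio is $n\chi(a)+o(n)$. The tilt is bounded, so the third and fifth conditions in \eqref{seed} follow from Hoeffding's inequality.

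For the fourth condition, Taylor's formula gives $\E[\xi_{ij}F(\sqrt nf_i)]=y_j\,\E F'(\sqrt nf_i)+O_\eps(y_j^2)$. Since $F'$ is odd, the Berry--Esseen theorem gives $\E F'(\sqrt nf_i)=O_\eps(n^{-1/4})$. So $\sum_{i\in B}X_{ij}$ has mean $O_\eps(1)$ under the new law, and Hoeffding's inequality applies again.

Thus \eqref{seed} holds with probability tending to one under the new law. Undoing the change of measure shows that $(a,b)$ can be planted at cost $b^2/(4K')+\chi(a)$. This completes the proof of \eqref{lb}.

\subsection*{End of the proof}

We check that $I_p$ is strictly increasing. Let $2\le x<x'$, and let $s_1<s_3$ be the values of $1/G$ at $x$ and $x'$. Fix $s_2\in(s_1,s_3)$ and write $c(x,s)=\min(\gamma_ps^2,\Psi_p(sx))$. For $s\le s_2$,
$$J(x',s)+c(x',s)\ge J(x,s)+c(x,s)+J(x',s_2),\qquad J(x',s_2)>0 .$$
For $s\ge s_2$, Lemma \ref{psi} gives $c(x',s)\ge c(x,s_2)>c(x,s_1)\ge I_p(x)$. Hence $I_p(x')>I_p(x)$.

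By \eqref{ub} and \eqref{tight}, $\limsup_n\frac1n\log\Pp_d(\lambda\ge x+\delta)\le-I_p(x+\delta)<-I_p(x)$. Subtracting this from \eqref{lb}, we find that for $x>2$,
$$\lim_{\delta\to0}\liminf_{n\to\infty}\frac1n\log\Pp_d(|\lambda-x|<\delta)=\lim_{\delta\to0}\limsup_{n\to\infty}\frac1n\log\Pp_d(|\lambda-x|<\delta)=-I_p(x).$$
By \eqref{mw} and \eqref{conc}, $\Pp_d(\lambda\le2-\delta)$ is superexponentially small. So the same identity holds for $x<2$, and for $x=2$, where $I_p(2)=0$. These local estimates give a weak LDP \cite[Theorem 4.1.11]{DZ}. With \eqref{tight}, it is a full LDP with a good rate function \cite[Lemma 1.2.18]{DZ}. \qed

\section{Study of the rate function}\label{study}

We prove the four statements that follow Theorem \ref{main}. Write $\kappa=\kappa_p$. Taking $s=0$ shows that $I_p(x)\le J(x,0)$, and only $s\in[G,1/G]$ can do better. On this interval, using $Gx=1+G^2$,
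\begin{equation}\label{gain}
J(x,0)-J(x,s)=\chi(sx)-\frac{s^2}4+c_x,\qquad c_x=\frac{G^2}4-\chi(1+G^2)\in\Big[0,\frac{G^2}4\Big].
\end{equation}

\begin{enumerate}
\item {\it Near the edge.} For $s\ge G$, the second term in \eqref{rate} is at least $\min(\gamma_pG^2,\Psi_p(1+G^2))$. This stays bounded away from zero as $x\downarrow2$, while $J(x,0)\to0$. So $I_p(x)=J(x,0)$ for $x$ close to $2$.

\item {\it The case $p=1/2$.} Here $\gamma_p=\infty$, and $\Psi_p\ge\chi$ on $[1,\infty)$ by Lemma \ref{psi}. By \eqref{gain}, $J(x,0)-J(x,s)\le\chi(sx)$. So $I_p(x)=J(x,0)$.

\item {\it The case $p\neq1/2$.} Fix $u>0$. Let $\pi$ be $\mathrm{Ber}(1-p)^{\otimes k}$ with probability $u/k$ and $\mathrm{Ber}(p')^{\otimes k}$ otherwise, where $p'=p+O(1/k)$ makes the marginals equal to $\mathrm{Ber}(p)$. As $k\to\infty$, the largest eigenvalue tends to $1+u(1-2p)^2/(p(1-p))$. By convexity, the entropy is at most $u(1-2p)\log\frac{1-p}p+O(1/k)$. Hence $\Psi_p(a)\le(a-1)/(2\kappa)$ for $a\ge1$. Take $s=(1-1/\kappa)x$ and use $J(x,s)\le(x-s)^2/4$. This gives
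$$I_p(x)\le\big(1-(1-1/\kappa)^2\big)\frac{x^2}4,$$
which is smaller than $J(x,0)\sim x^2/4$ for $x$ large.

\item {\it The case $p<1/2$ and $\varrho x^2\ge5$.} Put $\omega(s)=\chi(sx)-s^2/(4\varrho)$. By \eqref{gain} and Lemma \ref{psi}, for $s\in[G,1/G]$,
$$J(x,0)-J(x,s)-\gamma_ps^2=\omega(s)+c_x,\qquad J(x,0)-J(x,s)-\Psi_p(sx)\le\varrho\,\omega(s)+c_x .$$
We have $\omega(1/x)<0$, while $\omega(3.5/x)\ge\chi(3.5)-3.5^2/20>0$. The critical points of $\omega$ are the two roots of $s^2/\varrho-xs+1$, and they lie in $(G,1/G)$. So the maximum of $\omega$ on $[1/x,\infty)$ is positive and is attained at the larger root $s_+$. Since $\varrho<1$, we get $I_p(x)=J(x,0)-\omega(s_+)-c_x$. This is the announced formula.
\end{enumerate}

We can also see that the degree constraint changes the rate. Fix $x>2$ and let $p$ be small. Under $\Pp$, a given vertex has degree at least $2x^2pn$ with probability at least $e^{-C_xpn}$, and then $\|X\|\ge x$. On the other hand, separating $s\le1$ from $s\ge1$ in \eqref{rate} shows that $I_p(x)$ and $I_{1-p}(x)$ are both at least $\min(J(x,1),\chi(2)/\kappa)$. By Theorems \ref{main} and \ref{least}, for $n$ large,
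$$\Pp_d(\|X\|\ge x)\le e^{-c\,p\log(1/p)\,n},\qquad\text{whereas}\qquad\Pp(\|X\|\ge x)\ge e^{-C_xpn}.$$

\section{The case of the smallest eigenvalue}

We prove Theorem \ref{least}. The complement of our graph is a uniformly random $(n-1-d)$-regular graph, and its second eigenvalue is $-1-\lambda_n$. So the LDP follows from Theorem \ref{main}.

Now fix $x>2$, put $\theta=1/G$, and let $p\to0$. For $t\ge0$ we have $\Lambda_{1-p}(t)\le t^2/2$, because the tilted variance is at most one. For any $\phi$, the pairs with $\phi_i\phi_j<0$ contribute at most $|\phi|^4/2$ to $\sum\phi_i^2\phi_j^2$. Hence $K_{1-p}\le1+\kappa_p/2$, that is,
$$\gamma_{1-p}\ge\frac1{2\kappa_p}=p\log(1/p)+o(p).$$
Since $J(x,s)\ge c(\theta-s)^2$ on $[0,\theta]$, with $c>0$ depending on $x$, it follows that
\begin{equation}\label{block}
\inf_{s\ge0}\{J(x,s)+\gamma_{1-p}s^2\}\ge\theta^2p\log(1/p)+o(p).
\end{equation}

Next, fix $k$ large. Let $\pi$ be the law on $\{0,1\}^k$ under which, with probability $up$, all coordinates equal one. Otherwise they are independent, with the parameter that makes the marginals $\mathrm{Ber}(p)$. The correlation between two coordinates is $u(1-p)/(1-up)$. We choose $u=\theta^2/(k-1)+O(p)$ so that the largest eigenvalue is $1+\theta^2=\theta x$. Separating the configuration $(1,\dots,1)$ from the others, we find that the entropy of $\pi$ is
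$$p\Big[u(k-1)\log\frac1p+u\log u-u+k\big((1-u)\log(1-u)+u\big)\Big]+o(p).$$
Since $(1-u)\log(1-u)+u\le u^2$ and $J(x,\theta)=0$,
$$I_{1-p}(x)\le\Psi_p(\theta x)\le\theta^2p\log(1/p)+pu\,(\log u-1+ku)+o(p).$$
For $k$ large, $u$ is small and $ku$ is close to $\theta^2$, so $\log u-1+ku<0$. Comparing with \eqref{block} completes the proof. \qed

\end{document}
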